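\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[The genus of a pseudo-Anosov stretch factor]{The genus of a pseudo-Anosov stretch factor is governed by regular polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the sets of numbers that occur as pseudo-Anosov stretch factors on a single surface. The answer is in terms of the location of Galois conjugates. For a bi-Perron unit $\lambda$ of degree $d$, let $\kappa$ be the least number such that every other conjugate of $\lambda^{\pm1}$, divided by $\lambda$, lies in the convex hull of the $k$th roots of unity for some $3\le k\le\kappa$. We show that the least genus in which $\lambda$ is a stretch factor lies between $\kappa/180$ and $Cd^7\kappa$. All large powers of $\lambda$ occur in genus at most $104d^2$. We also prove a converse to a theorem of Shin and Strenner: if $\lambda$ has no conjugate on the unit circle, then a power of $\lambda$ arises from Penner's construction, with a collection of curves that depends only on $d$.
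\end{abstract}

\maketitle

\section{Introduction}

Let $S_g$ be the closed orientable surface of genus $g\ge1$. All homeomorphisms in this paper preserve orientation, and Anosov maps of the torus count as pseudo-Anosov. The stretch factor of a pseudo-Anosov map of $S_g$ is a \emph{bi-Perron unit} \cite{Fried}. This means that it is an algebraic unit $\lambda>1$ and that $1/\lambda<|\sigma|<\lambda$ for each Galois conjugate $\sigma\ne\lambda^{\pm1}$. Its degree is at most $6g-6$ when $g\ge2$ \cite{Thurston88}. Our goal is to find out what else the surface imposes on the number.

Strenner \cite{StrennerDense} proved that the Galois conjugates of the stretch factors on $S_g$ are dense in $\CC$ for every $g\ge2$. We show that, once divided by the stretch factor, the conjugates detect the genus.

For a bi-Perron unit $\lambda$, let $g(\lambda)$ be the least $g$ such that $\lambda$ is a stretch factor on $S_g$, and let $\Sigma(\lambda)$ be the set of Galois conjugates of $\lambda$ and of $1/\lambda$. For $k\ge3$, let $\Pi_k$ be the convex hull of the $k$th roots of unity. For $|z|<1$, let $\nu(z)$ be the least $k\ge3$ with $z\in\Pi_k$, and define
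\[
\kappa(\lambda)=\max\{\nu(\sigma/\lambda):\sigma\in\Sigma(\lambda),\ \sigma\ne\lambda\}.
\]
Our main result determines $g(\lambda)$ up to a factor that is polynomial in the degree.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that every bi-Perron unit $\lambda$ of degree $d$ satisfies
\[
\frac{\max\{d,\kappa(\lambda)\}}{180}\le g(\lambda)\le Cd^7\kappa(\lambda).
\]
The upper bound holds even if the invariant foliations are required to be orientable.
\end{theorem}

So the degree and the polygons are the only obstructions to realizing a family of bi-Perron units on one surface.

\begin{corollary}\label{cor:single}
For a set $\Lambda$ of real numbers, the following are equivalent.
\begin{enumerate}[(i)]
\item There is a $g$ such that every $\lambda\in\Lambda$ is a stretch factor on $S_g$.
\item There is a $k$ such that every $\lambda\in\Lambda$ is a bi-Perron unit of degree at most $k$ with $\sigma/\lambda\in\Pi_3\cup\dots\cup\Pi_k$ for all $\sigma\in\Sigma(\lambda)$.
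\end{enumerate}
\end{corollary}

For example, $\Pi_4$ contains $[-1,1]$, so all totally real bi-Perron units of a given degree occur on a single surface. So do all Salem numbers of a given degree, because $\Pi_3$ contains the disk of radius $1/2$ and only finitely many of them are less than $2$. We also obtain a normalized counterpart of Strenner's density theorem.

\begin{corollary}\label{cor:region}
Let $\cN_g$ be the closure of the set of ratios $\sigma/\lambda$, where $\lambda$ is a stretch factor in genus at most $g$ and $\sigma$ is a Galois conjugate of $\lambda$. There is an absolute constant $c>0$ such that
\[
\bigcup_{3\le k\le cg}\Pi_k\ \subset\ \cN_g\ \subset\bigcup_{3\le k\le180g}\Pi_k .
\]
\end{corollary}

\subsection*{Relation to Fried's problem}
Fried \cite{Fried} asked whether every bi-Perron unit has a power that is a stretch factor; see also \cite[Section 10]{Margalit}. The finiteness of $g(\lambda)$ in Theorem~\ref{thm:main} implies a positive answer, with no power needed. Our subject is the finer question of which surface is required. In Fried's setting, where powers are allowed, the genus is at most quadratic in the degree.

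\begin{theorem}\label{thm:quadratic}
Let $\lambda$ be a bi-Perron unit of degree at most $d$ such that $|\sigma|\le\lambda/(60d)$ for all $\sigma\in\Sigma(\lambda)\smallsetminus\{\lambda\}$. Then $g(\lambda)\le104d^2$. For every even $d\ge 4$, some of these units have $g(\lambda)>d^2/48$.
\end{theorem}

All sufficiently large powers of any bi-Perron unit of degree at most $d$ satisfy the hypothesis. The last statement shows that the exponent $7$ in Theorem~\ref{thm:main} cannot be lowered below $2$. We do not know its optimal value.

\subsection*{Penner's construction}
Let $\mathcal C=A\cup B$ be a filling pair of multicurves. Penner \cite{Penner88} showed that a product of positive twists about curves of $A$ and negative twists about curves of $B$ is pseudo-Anosov if it involves every curve. Shin and Strenner \cite{ShinStrenner} proved that the resulting stretch factors have no Galois conjugates on the unit circle. In the other direction, Strenner \cite{StrennerDense} found collections $\mathcal C$ for which the conjugates are dense in $\CC$. We show that, up to powers, the unit circle is the only obstruction.

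\begin{theorem}\label{thm:penner}
For every $d$ there is a filling pair of multicurves $\mathcal C_d$ on a closed surface such that, for every bi-Perron unit $\lambda$ of degree at most $d$, the following are equivalent.
\begin{enumerate}[(i)]
\item No Galois conjugate of $\lambda$ lies on the unit circle.
\item A power of $\lambda$ is a stretch factor arising from Penner's construction.
\item A power of $\lambda$ is a stretch factor arising from Penner's construction with the curves $\mathcal C_d$.
\end{enumerate}
\end{theorem}

\subsection*{Related results}
Pankau \cite{Pankau} realized a power of every Salem number by Thurston's construction. Liechti and Pankau \cite{LiechtiPankau} showed that, up to powers, this construction yields exactly the bi-Perron units whose conjugates are real or unimodular. A preprint of Kenyon \cite{Kenyon} builds pseudo-Anosov maps from toral automorphisms, and in particular treats cubic Pisot units. The degrees of the stretch factors on $S_g$ were found by Strenner \cite{StrennerDegrees}.

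Our lower bounds use known methods. Baik, Rafiqi and Wu \cite{BRW} showed by counting that a typical bi-Perron unit needs genus at least quadratic in its degree, and the last statement of Theorem~\ref{thm:quadratic} is their argument. Yazdi \cite{YazdiLower}, following an idea of Lind, bounded the size of a nonnegative matrix with given spectral radius from below in terms of a complex conjugate. He deduced that this size is unbounded on bi-Perron units of degree at most $6$. The lower bound in Theorem~\ref{thm:main} is of the same nature, and rests on an inequality of Dmitriev and Dynkin \cite{DD}. Unions of the polygons $\Pi_k$ appear in the work of Perfect and Mirsky \cite{PerfectMirsky} on doubly stochastic matrices.

The upper bounds are the main contribution. For nonnegative matrices in place of surface maps, realization is due to Lind \cite{Lind}; see also \cite{Thurston14}. Yazdi \cite{YazdiUpper} bounded the size of such a matrix in terms of the degree, the spectral gap and the discriminant. Like these authors, we round a real model to an integral one, and like Boyle and Lind \cite{BoyleLind}, we work with polynomial matrices.

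\subsection*{Sketch of the proof}
In Section~\ref{sec:criterion} we give a criterion for $\lambda$ to be a stretch factor. It asks for a matrix of Laurent polynomials that is singular at $\lambda$ and has a certain symmetry and sign pattern. From such a matrix we build a translation surface tiled by parallelograms. Its genus is bounded in terms of the degree of the matrix and the number of its nonzero coefficients, regardless of how large these coefficients are.

In Section~\ref{sec:approx} we construct a sparse matrix of this kind for every $\lambda$. A point of $\Pi_k$ is an eigenvalue of a stochastic circulant matrix of size $k$. This gives an approximate solution with real coefficients, which we correct to an exact solution with integer coefficients. In Section~\ref{sec:bounds} we prove the lower bound, and deduce Theorem~\ref{thm:main} and its corollaries. Theorems~\ref{thm:quadratic} and~\ref{thm:penner} are proved in Sections~\ref{sec:quadratic} and~\ref{sec:penner}.

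\section{Stretch factors from matrices of Laurent polynomials}\label{sec:criterion}

In this section we reduce the construction of pseudo-Anosov maps to an algebraic problem. We write $X[\alpha,\beta]$ for the entries of a matrix $X$.

\begin{definition}\label{def:adapted}
Let $\lambda>1$ and $m\ge2$. An $r\times r$ matrix
\begin{equation}\label{eq:H}
H(x)=(x^m+x^{-m})I-\sum_{|j|<m}X_jx^j
\end{equation}
is \emph{adapted} to $\lambda$ if the following hold.
\begin{enumerate}
\item[(A1)] The $X_j$ are nonnegative integer matrices and $X_{-j}=X_j^T$.
\item[(A2)] The diagonal entries of $X_0$ and $X_1$ are positive, and $\sum_jX_j$ is irreducible.
\item[(A3)] There are positive vectors $w,w'$ with $H(\lambda)w=H(1/\lambda)w'=0$ and $w_\alpha w'_\beta<\lambda^2w'_\alpha w_\beta$ for all $\alpha,\beta$.
\end{enumerate}
\end{definition}

\begin{theorem}[Criterion for stretch factors]\label{thm:criterion}
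Suppose that $H$ is adapted to $\lambda$, and let $N$ be the total number of nonzero entries of the matrices $X_j$. Then $\lambda$ is the stretch factor of a pseudo-Anosov map with orientable foliations on a closed surface of genus at most $4mN+1$.
\end{theorem}

The proof is a variant of Thurston's construction \cite{Thurston88}, with parallelograms in place of rectangles. As in Penner's examples \cite{Penner91}, the map is a multitwist composed with a symmetry of finite order. Related constructions are the Coxeter monodromies of \cite{Hironaka,Leininger} and the staircase moves of \cite{DU}.

Throughout the section, put $M=2m$ and $Y_j=X_{j-m}$ for $0<j<M$. Thus $Y_{M-j}=Y_j^T$.

\subsection{A square-tiled surface}\label{sec:squares}
We build a surface $S$ with horizontal cylinders $a_{\alpha,k}$ and vertical cylinders $b_{\alpha,k}$, where $1\le\alpha\le r$ and $k\in\ZZ/2M$. For each $(\alpha,\beta,j,k)$ with $Y_j[\alpha,\beta]>0$, take a \emph{packet} of $Y_j[\alpha,\beta]$ squares, numbered $1,2,\dots$, and assign it to both $a_{\alpha,k}$ and $b_{\beta,k+j}$. There are $2MN=4mN$ packets.

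Order the squares assigned to each cylinder cyclically, in such a way that the squares of each packet are consecutive and appear in increasing order. Glue the right side of each square to the left side of the next square of its horizontal cylinder. Glue the top of each square to the bottom of the next square of its vertical cylinder. The result is a closed oriented surface $S$.

We choose the cyclic orders for $k=0$ and translate them to the other values of $k$. Then the shift $k\mapsto k+1$ defines a homeomorphism $\rho$ of $S$.

\begin{lemma}\label{lem:genus}
The surface $S$ is connected and has genus at most $4mN+1$.
\end{lemma}

\begin{proof}
By (A2), the cylinder $b_{\alpha,k+m+1}$ crosses both $a_{\alpha,k}$ and $a_{\alpha,k+1}$. So all cylinders with first index $\alpha$ lie in one component. Since $\sum X_j$ is irreducible, this component does not depend on $\alpha$.

Consider a packet of $y$ squares and let $1\le i\le y-2$. Starting from square $i$, going right and then up leads to square $i+2$, and so does going up and then right. Hence exactly four corners meet at the upper right vertex of square $i$, and this vertex is the upper right vertex of no other square. If there are $s$ squares in total, we have found at least $s-8mN$ vertices. There are $2s$ edges, so $\chi(S)\ge-8mN$.
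\end{proof}

\subsection{Tilings by parallelograms}
Suppose that a vector $v(c)\in\RR^2$ is assigned to each cylinder $c$, and that
\begin{equation}\label{eq:orient}
\det(v(b),v(a))>0
\end{equation}
whenever a horizontal cylinder $a$ and a vertical cylinder $b$ share a square. Identify each square of $a\cap b$ affinely with a parallelogram, so that its horizontal sides have vector $v(b)$ and its vertical sides have vector $v(a)$. Glued sides have the same vector, so this defines a translation structure on $S$.

The \emph{holonomy} $h(c)$ of a cylinder $c$ is the sum of the side vectors along one of its boundary circles. It equals the sum of the vectors of the cylinders crossing $c$, counted with multiplicity.

\begin{lemma}\label{lem:recut}
Let $v$ and $v'$ be two assignments satisfying \eqref{eq:orient}. Suppose that no two of the cylinders on which they differ share a square, and that $v(c)-v'(c)=\pm h(c)$ for each such cylinder $c$. Then the two translation surfaces are isomorphic.
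\end{lemma}

\begin{proof}
Let $c$ be a cylinder on which the assignments differ. They agree on the cylinders crossing $c$. So, for both structures, one boundary line of the universal cover of $c$ develops onto the same polygonal line $L$, and $L+h(c)=L$.

By \eqref{eq:orient}, all edges of $L$ cross the direction of $v(c)$ in the same sense. Therefore, in the first structure, the universal cover of $c$ develops homeomorphically onto the closed region between $L$ and $L+v(c)$. In the second structure it develops onto the region between $L$ and $L+v'(c)=L+v(c)$, which is the same region.

The identity map of this region descends to a translation isomorphism between the two structures on $c$. Since $v(c)-v'(c)$ is a deck translation, this isomorphism is the identity on both boundary circles. (Topologically it is a Dehn twist.) Do this for each such $c$, and extend by the identity.
\end{proof}

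\subsection{The affine map}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
For $k\in\ZZ$, let $v_{\alpha,k}=(\lambda^kw_\alpha,\lambda^{-k}w'_\alpha)\in\RR^2$. Condition (A3) gives
\begin{gather}
v_{\alpha,k}+v_{\alpha,k+M}=\sum_{\beta}\sum_{0<j<M}Y_j[\alpha,\beta]\,v_{\beta,k+j},\label{eq:rec}\\
\det(v_{\beta,k+j},v_{\alpha,k})=\lambda^jw_\beta w'_\alpha-\lambda^{-j}w'_\beta w_\alpha>0\qquad(j\ge1).\label{eq:det}
\end{gather}

For $t\in\{0,1\}$ we define an assignment $v^t$. Given $k\in\ZZ/2M$, let $k'$ be the integer in $[t,t+M)$ that is congruent to $k$ modulo $M$. Set
\[
v^t(a_{\alpha,k})=v^t(b_{\alpha,k})=
\begin{cases}
\phantom{-}v_{\alpha,k'}&\text{if }k'\equiv k\pmod{2M},\\
-v_{\alpha,k'}&\text{otherwise.}
\end{cases}
\]
Suppose that $v^t(a_{\alpha,k})=s\,v_{\alpha,k'}$ with $s=\pm1$, and let $0<j<M$. Then $v^t(b_{\beta,k+j})$ equals $s\,v_{\beta,k'+j}$ if $k'+j<t+M$, and $-s\,v_{\beta,k'+j-M}$ otherwise. In both cases \eqref{eq:orient} follows from \eqref{eq:det}. We obtain two translation surfaces $S^0$ and $S^1$.

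Let $D=\operatorname{diag}(\lambda,1/\lambda)$. We have $v^1(\rho(c))=Dv^0(c)$ for every cylinder $c$. So $\rho\colon S^0\to S^1$ is affine with derivative $D$.

The assignments $v^0$ and $v^1$ differ only on the cylinders with $k\in\{0,M\}$, and no two of these share a square. On such a cylinder the vector changes from $s\,v_{\alpha,0}$ to $-s\,v_{\alpha,M}$, where $s=1$ for $k=0$ and $s=-1$ for $k=M$. By \eqref{eq:rec} and the symmetry $Y_{M-j}=Y_j^T$, the holonomies are
\begin{align*}
h(a_{\alpha,k})&=s\sum_{\beta,j}Y_j[\alpha,\beta]\,v_{\beta,j}=s(v_{\alpha,0}+v_{\alpha,M}),\\
h(b_{\alpha,k})&=-s\sum_{\beta,j}Y_j[\beta,\alpha]\,v_{\beta,M-j}=-s(v_{\alpha,0}+v_{\alpha,M}).
\end{align*}
So Lemma~\ref{lem:recut} provides a translation isomorphism $S^1\to S^0$. Composing it with $\rho$ gives an affine automorphism of $S^0$ with derivative $D$. This is a pseudo-Anosov map with stretch factor $\lambda$, whose invariant foliations are the horizontal and vertical ones. Lemma~\ref{lem:genus} bounds the genus.
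\end{proof}

\subsection{An example}
Take $r=1$ and $H(x)=x^3+x^{-3}-x-x^{-1}-a$, where $a$ is a positive integer. This is adapted to its largest real root $\lambda$, with $w=w'=1$. So $g(\lambda)\le37$ for every $a$. The number $\lambda+1/\lambda$ is a root of $t^3-4t-a$. For $a=10$ this polynomial is irreducible and has two nonreal roots, so no power of $\lambda$ arises from Thurston's construction.

\section{Construction of adapted matrices}\label{sec:approx}

In this section we show that every bi-Perron unit has a sparse adapted matrix. Parts (ii) and (iii) of the following statement are needed only in Section~\ref{sec:penner}.

\begin{proposition}\label{prop:adapted}
There is an absolute integer constant $C_0\ge1$ with the following property. Let $\lambda$ be a bi-Perron unit of degree at most $d$, and put $l=C_0d^4$ and $m=3l$. Then there are a matrix $H$ of the form \eqref{eq:H} adapted to $\lambda$ and a number $\tau\ge\lambda^{2l}$ such that:
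\begin{enumerate}[(i)]
\item $X_j=0$ unless $|j|\le d$ or $|j|=l$, and each $X_j$ has at most $44d^2\kappa(\lambda)$ nonzero entries;
\item all entries of the $X_j$ are at most $2r\tau$, and for $|j|\le d$ the diagonal entries of $X_j$ are at least $\tau/2$;
\item if $|\sigma|\le\lambda/2$ for all $\sigma\in\Sigma(\lambda)\smallsetminus\{\lambda\}$, then $r=6d$, and the positions of the nonzero entries of the $X_j$ depend only on $d$.
\end{enumerate}
\end{proposition}

The proof occupies the rest of the section. Write $\Sigma=\Sigma(\lambda)$ and $\kappa=\kappa(\lambda)$. Inversion acts on $\Sigma$ without fixed points, so $|\Sigma|=2n$ for some $n\le d$. The polynomial
\[
P(x)=\prod_{\sigma\in\Sigma}(x-\sigma)
\]
is palindromic and has integer coefficients.

Put $E=(2\lambda)^{16d^3}$. We write $a\lesssim b$ if $|a|\le E^cb$ for an absolute constant $c$. These constants will not depend on $C_0$, which is chosen last. Dimitrov \cite{Dimitrov} (see also \cite{McKeeSmyth}) proved that a nonzero algebraic integer of degree at most $d$ that is not a root of unity has a conjugate of modulus at least $2^{1/(4d)}$. Thus $2\le\lambda^{4d}$, and so
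\begin{equation}\label{eq:large}
\lambda^l\ge E^{C_0/80}.
\end{equation}

\subsection{Regular polygons}
Let $|z|_k=\min\{s\ge0:z\in s\Pi_k\}$. If $z$ makes an angle $\phi\in[0,2\pi/k]$ with some $k$th root of unity, then
\begin{equation}\label{eq:gauge}
|z|_k=|z|\bigl(\cos\phi+\sin\phi\,\tan(\pi/k)\bigr).
\end{equation}
The polygon $\Pi_k$ is closed under multiplication, and it contains the disk of radius $\cos(\pi/k)\ge1-5/k^2$.

\begin{lemma}\label{lem:gap}
Let $\sigma\in\Sigma\smallsetminus\{\lambda\}$ and $z=\sigma/\lambda$. Then $|z|\le1-1/E$ and $|z|_{2\nu(z)}\le1-1/(2E)$. In particular, $\kappa\lesssim1$.
\end{lemma}

\begin{proof}
The positive algebraic integer $\lambda^2-\sigma\bar\sigma$ has at most $8d^3$ conjugates, each of modulus at most $2\lambda^2$. Its norm is a nonzero integer, so
\[
1-|z|\ge\frac{\lambda^2-\sigma\bar\sigma}{2\lambda^2}\ge(2\lambda^2)^{-8d^3}\ge\frac1E .
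\]
It follows that $\nu(z)\le\lceil E\rceil$. Now let $k=\nu(z)$, and let $\phi\le\pi/k$ be the angle between $z$ and the nearest $k$th root of unity. Formula \eqref{eq:gauge} applies with this $\phi$ to both $k$ and $2k$. Since $\tan(\pi/2k)\le\frac12\tan(\pi/k)$, we get $|z|_{2k}\le\frac12(|z|+|z|_k)\le1-1/(2E)$.
\end{proof}

\subsection{Functions on the set of conjugates}
Let $\cF$ be the real algebra of functions $\varphi\colon\Sigma\to\CC$ with $\varphi(\bar\sigma)=\overline{\varphi(\sigma)}$. Call $\varphi$ \emph{integral} if it is the restriction of a Laurent polynomial with integer coefficients.

For a matrix $A$ over $\cF$, let $\|A\|$ be the largest modulus of a value of an entry. Define $A^*(\sigma)=A(1/\sigma)^T$, and call $A$ \emph{Hermitian} if $A^*=A$. The \emph{support} of a matrix is the set of positions of its nonzero entries.

\begin{lemma}\label{lem:round}
\begin{enumerate}[(i)]
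\item For every matrix $A$ over $\cF$ there is an integral matrix $A'$ with $\|A-A'\|\lesssim1$ whose support is contained in that of $A$. If $A$ is Hermitian, then $A'$ can be taken to be Hermitian.
\item Every integral Hermitian matrix $A$ is the restriction of a sum $\sum_{|j|\le d}A_jx^j$, where the $A_j$ are integer matrices with $A_{-j}=A_j^T$, with entries $\lesssim\|A\|$, and with support contained in that of $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each $\varphi\in\cF$ is the restriction of a unique Laurent polynomial $\hat\varphi$ with exponents in $(-n,n]$, namely
\[
\hat\varphi(x)=x^{1-n}\sum_{\sigma\in\Sigma}\frac{\sigma^{n-1}\varphi(\sigma)}{P'(\sigma)}\cdot\frac{P(x)}{x-\sigma}.
\]
By uniqueness, $\hat\varphi$ is real. The coefficients of $P(x)/(x-\sigma)$ and the numbers $P'(\sigma)$ have modulus at most $(2\lambda)^{2n}$. The product of the $P'(\sigma)$ is a nonzero integer, so $|P'(\sigma)|\ge(2\lambda)^{-4n^2}$. Hence the coefficients of $\hat\varphi$ are $\lesssim\|\varphi\|$.

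If $\varphi$ is integral, then these coefficients are integers, because $P$ is monic with constant term $1$. If $\varphi^*=\varphi$, then $\hat\varphi(1/x)=\hat\varphi(x)$. Indeed, the symmetric Laurent polynomials with exponents in $(-n,n)$ inject into the space of such functions, and both spaces have real dimension $n$.

For (ii), apply $\varphi\mapsto\hat\varphi$ to the entries on and above the diagonal, and define the others by symmetry. For (i), round down the coefficients of $\hat\varphi$ for each entry $\varphi$. This changes the values on $\Sigma$ by at most $2n\lambda^n$. In the Hermitian case, again treat only the entries on and above the diagonal.
\end{proof}

\subsection{A real model}
Complex conjugation and inversion generate a group that acts on $\Sigma\smallsetminus\{\lambda^{\pm1}\}$. Choose orbit representatives $\sigma_1,\dots,\sigma_s$ with $|\sigma_i|\ge1$, and note that $s<d$. Put $z_i=\sigma_i/\lambda$ for $i\le s$ and $z_i=0$ for $s<i\le d$. Let $\varepsilon=1/(2E)$.

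Fix $i$, and let $k=2\nu(z_i)$ and $\omega=e^{2\pi\sqrt{-1}/k}$. By Lemma~\ref{lem:gap}, we have $z_i^{2l}\in(1-\varepsilon)\Pi_k$. Every point of a convex polygon lies in a triangle spanned by three of its vertices. So we can write
\[
z_i^{2l}=\sum_{h\in\ZZ/k}b_h\omega^h,\qquad b_h\ge0,\qquad\sum_hb_h=1-\varepsilon,
\]
with at most three nonzero $b_h$. Under the hypothesis of part (iii) of the proposition, we instead take $k=3$ and $b_h=\frac13\bigl(1-\varepsilon+2\operatorname{Re}(z_i^{2l}\omega^{-h})\bigr)$. These numbers satisfy the same equations and are all at least $1/6$.

Let $B_i$ be the circulant matrix with $B_i[\alpha,\beta]=b_{\beta-\alpha}$, and let $\chi_i=(\omega^\alpha)_{\alpha\in\ZZ/k}$. The rows and columns of $B_i$ sum to $1-\varepsilon$, and
\begin{equation}\label{eq:eigen}
B_i\chi_i=z_i^{2l}\chi_i,\qquad B_i^T\chi_i=\bar z_i^{\,2l}\chi_i .
\end{equation}
If $z_i$ is real, replace $\chi_i$ by its real part. Then \eqref{eq:eigen} still holds, and the coordinate of $\chi_i$ with index $0$ is still $1$.

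Let $B'=B_1\oplus\dots\oplus B_d$, a matrix of size $r'\le2d\kappa$, and extend each $\chi_i$ by zero to a vector of this size. Call the index $0$ of each block a \emph{hub}. Define a symmetric matrix $F'$ of size $r'$ as follows. For $\alpha\ne\beta$, set $F'[\alpha,\beta]=1$ if $\alpha$ or $\beta$ is a hub or if $B'[\alpha,\beta]+B'[\beta,\alpha]>0$, and set $F'[\alpha,\beta]=0$ otherwise. Choose the diagonal entries so that all rows sum to $r'$; they are then positive. Finally, let $r=2r'$ and
\[
B=\begin{pmatrix}B'&0\\0&B'\end{pmatrix},\qquad F=\begin{pmatrix}F'&F'\\F'&F'\end{pmatrix}.
\]
The support of $F$ contains the supports of $I$, $B$ and $B^T$. Since $d\ge2$, it has at most $4(2d+7)r'\le44d^2\kappa$ elements. Note also that $r\lesssim1$, so $\|AA'\|\lesssim\|A\|\|A'\|$ for all the matrices and vectors below.

Let $\psi(x)=\sum_{|j|\le d}x^j$ and $\tau=\varepsilon\lambda^{3l}/(r\psi(\lambda))$. Then $\lambda^{3l}\lesssim\tau\le\lambda^{3l}$. Our model is
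\[
H_0(x)=(x^{3l}+x^{-3l})I-\lambda^{2l}(x^lB+x^{-l}B^T)-\tau\psi(x)F .
\]
As a matrix over $\cF$ it is Hermitian, and $\|H_0\|\lesssim\lambda^{3l}$. Define $v\in\cF^r$ by
\begin{gather*}
v(\lambda)=v(1/\lambda)=\tfrac1d(1,\dots,1),\\
v(\sigma_i)=v(1/\bar\sigma_i)=(\chi_i,-\chi_i),\qquad v(\bar\sigma_i)=v(1/\sigma_i)=(\bar\chi_i,-\bar\chi_i)\qquad(i\le s).
\end{gather*}
These formulas are consistent also when $\sigma_i$ is real or unimodular. Let $u\in\ZZ^r$ be the indicator vector of the $d$ hubs among the first $r'$ indices. Then $u^Tv=1$ on all of $\Sigma$.

\begin{lemma}\label{lem:model}
$\|H_0v\|\lesssim\lambda^l$.
\end{lemma}

\begin{proof}
The matrices $H_0(\lambda^{\pm1})$ multiply $(1,\dots,1)$ by
\[
\lambda^{3l}+\lambda^{-3l}-(1-\varepsilon)(\lambda^{3l}+\lambda^l)-\varepsilon\lambda^{3l}=\lambda^{-3l}-(1-\varepsilon)\lambda^l .
\]
Now let $\sigma=\sigma_i$. The matrix $F$ annihilates $v(\sigma^{\pm1})$. So by \eqref{eq:eigen}, the matrix $H_0(\sigma^{\pm1})$ multiplies $v(\sigma^{\pm1})$ by
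\[
\sigma^{3l}+\sigma^{-3l}-\sigma^{2l}\sigma^l-\bar\sigma^{2l}\sigma^{-l}=\sigma^{-3l}-\bar\sigma^{2l}\sigma^{-l}.
\]
This has modulus at most $1+\lambda^l$. The remaining points of $\Sigma$ are complex conjugates of these.
\end{proof}

\subsection{Passing to integers}

\begin{proof}[Proof of Proposition~\ref{prop:adapted}]
We first find an integral Hermitian matrix near $H_0$ that is exactly singular. Let $T=\lceil\lambda^l\rceil$. By Lemma~\ref{lem:round}(i), there is an integral vector $\xi$ with $\|\xi-Tv\|\lesssim1$. The function $T-u^T\xi$ is integral and has norm $\lesssim1$. Adding it to one hub coordinate of $\xi$, we may assume that $u^T\xi=T$. Then
\[
Z=TI-\xi u^T
\]
is integral and $Z\xi=0$. By the same lemma, there is an integral Hermitian matrix $A$, supported in the support of $F$, with $\|A-T^{-2}H_0\|\lesssim1$. Put
\[
H_1=Z^*AZ .
\]
This matrix is integral and Hermitian, and $H_1\xi=0$. It differs from $T^2A$ only in the rows and columns of hubs, so it is supported in the support of $F$.

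Let $Z_0=T(I-vu^T)$. The matrices $Z$, $Z_0$, $A$ and $T^{-2}H_0$ all have norm $\lesssim\lambda^l$, and $\|Z-Z_0\|\lesssim1$. Therefore $\|H_1-T^{-2}Z_0^*H_0Z_0\|\lesssim\lambda^{2l}$. Moreover,
\[
T^{-2}Z_0^*H_0Z_0-H_0=-(H_0v)u^T-u(H_0v)^*+(v^*H_0v)uu^T
\]
has norm $\lesssim\lambda^l$ by Lemma~\ref{lem:model}. Hence $\|H_1-H_0\|\lesssim\lambda^{2l}$.

Next we represent $H_1$ by a matrix of the form \eqref{eq:H}. Let $G$ be obtained from $\lambda^{2l}B$ by rounding each entry down, and let
\[
H_2(x)=(x^{3l}+x^{-3l})I-x^lG-x^{-l}G^T-\lfloor\tau\rfloor\psi(x)F .
\]
Then $\|H_2-H_0\|\lesssim\lambda^l$. So $H_2-H_1$ is an integral Hermitian matrix of norm $\lesssim\lambda^{2l}$, supported in the support of $F$. Let $\sum_{|j|\le d}D_jx^j$ represent it as in Lemma~\ref{lem:round}(ii). Then $H=H_2-\sum D_jx^j$ agrees with $H_1$ on $\Sigma$. It has the form \eqref{eq:H} with
\[
X_j=\lfloor\tau\rfloor F+D_j\quad(|j|\le d),\qquad X_l=G,\qquad X_{-l}=G^T,
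\]
and with all other $X_j$ equal to zero. This gives (i).

Now we choose $C_0$. The entries of $D_j$ are $\lesssim\lambda^{2l}$, while $\lambda^{3l}\lesssim\tau$. By \eqref{eq:large}, if $C_0$ is large enough, then $\tau\ge\lambda^{2l}\ge6$ and the entries of $D_j$ have modulus at most $\tau/4$. So for $|j|\le d$, the matrix $X_j$ has the same support as $F$, and its nonzero entries lie in $[\tau/2,2r\tau]$. The entries of $G$ lie in $[0,\tau]$. This proves (A1) and (ii). It also proves (A2), since $F$ is symmetric and has a positive diagonal and a positive row.

For (A3), take $w=\xi(\lambda)$ and $w'=\xi(1/\lambda)$. They are annihilated by $H(\lambda)$ and $H(1/\lambda)$, respectively. Each of their coordinates has the form $(T/d)(1+\eta)$ with $\eta\lesssim\lambda^{-l}$. By \eqref{eq:large}, if $C_0$ is large enough, then $|\eta|\le1/(10E)$. Hence $w$ and $w'$ are positive, and
\[
\frac{w_\alpha w'_\beta}{w'_\alpha w_\beta}<1+\frac1E<\lambda^2,
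\]
where the last inequality is Lemma~\ref{lem:gap} for $\sigma=1/\lambda$.

Finally, under the hypothesis of (iii), each $B_i$ is a $3\times3$ matrix with entries at least $1/6$. So $r=6d$, and the supports of $F$ and $G$ depend only on $d$.
\end{proof}

\section{Bounds on the genus}\label{sec:bounds}

In this section we prove Theorem~\ref{thm:main} and its corollaries. We use the following inequality of Dmitriev and Dynkin \cite{DD}; see also \cite{KelloggStephens}. If $N\ge3$ and $\zeta$ is an eigenvalue of a nonnegative $N\times N$ matrix of spectral radius $1$, then
\begin{equation}\label{eq:DD}
\operatorname{Re}\zeta+|\operatorname{Im}\zeta|\tan(\pi/N)\le1 .
\end{equation}

\begin{lemma}\label{lem:lower}
If $z$ is an eigenvalue of such a matrix and $|z|<1$, then $\nu(z)\le10N$.
\end{lemma}

\begin{proof}
Let $\delta=1-|z|$. We may assume that $\delta<1/(20N^2)$, since otherwise $z\in\Pi_{10N}$. By Dirichlet's approximation theorem, there is a positive integer $q\le2N$ such that $\phi=|\arg z^q|\le\pi/N$. We have
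\[
\cos\phi+\sin\phi\tan\frac\pi N=1+\sin\phi\Bigl(\tan\frac\pi N-\tan\frac\phi2\Bigr)\ge1+\frac{2\phi}\pi\cdot\frac\pi{2N}=1+\frac\phi N .
\]
Applying \eqref{eq:DD} to the $q$th power of the matrix gives $|z|^q\phi/N\le1-|z|^q\le q\delta$. Since $|z|^q\ge1-q\delta\ge1/2$, we get $\phi/q\le2N\delta$. Thus $z$ makes an angle of at most $2N\delta$ with some $q$th root of unity.

Let $k$ be a multiple of $q$ with $8N\le k\le10N$. Then $\tan(\pi/k)\le4/k\le1/(2N)$. Applying \eqref{eq:gauge} to the $k$th root of unity nearest to $z$ gives $|z|_k\le|z|(1+\delta)\le1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:criterion} to the matrix of Proposition~\ref{prop:adapted}. Here $m=3C_0d^4$ and $N\le(2d+3)\cdot44d^2\kappa(\lambda)$, which gives the upper bound.

For the lower bound, let $\lambda$ be the stretch factor of a map of $S_g$. If $g=1$, then $d=2$ and $\kappa(\lambda)=3$. If $g\ge2$, puncture $S_g$ at the singularities, of which there are at most $4g-4$. The punctured surface has $|\chi|\le6g-6$. So the map has a Bestvina--Handel train track representative with at most $18g-18$ edges \cite{BH}. Its transition matrix is a nonnegative integer matrix with spectral radius $\lambda$.

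By \cite[Theorem 1.1]{BBK}, the characteristic polynomial of this matrix has a palindromic factor that vanishes at $\lambda$. Hence every element of $\Sigma(\lambda)$ is an eigenvalue. So $d\le18g$. After padding the matrix with zeros to size $18g$ and dividing it by $\lambda$, Lemma~\ref{lem:lower} gives $\kappa(\lambda)\le180g$.
\end{proof}

To pass from bounded genus to a single surface, we use branched covers.

\begin{lemma}\label{lem:stabilize}
For every $G$ there is a $G'$ such that each stretch factor in genus at most $G$ is a stretch factor on $S_g$ for all $g\ge G'$.
\end{lemma}

\begin{proof}
Let $f$ be a pseudo-Anosov map of $S_h$ with stretch factor $\lambda$, where $h\le G$. It has a Markov partition whose number $N\ge2$ of rectangles is bounded in terms of $G$, and whose transition matrix $U$ is primitive with spectral radius $\lambda$. The number of fixed points of $f^s$ differs from $\operatorname{tr}U^s$ by an amount bounded in terms of $N$. The difference comes from periodic points on the sides of rectangles, and each side contains at most one of these.

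By Wielandt's bound, $U^{N^2}$ has positive entries. Hence $\lambda^{N^2}\ge2$, and $\operatorname{tr}U^s\ge\lambda^{s-N^2}$ for $s\ge N^2$. On the other hand, $\operatorname{tr}U^j\le N\lambda^{s/2}$ for each proper divisor $j$ of $s$. So there is an $s_0$, depending only on $G$, such that $f$ has more than $2^{2G+1}$ orbits of least period $s$ for every $s\ge s_0$.

Two of these orbits give closed curves in the mapping torus with the same class in homology modulo $2$. The complement of these two curves then has a cohomology class modulo $2$ that is nonzero on both meridians. Its restriction to the fiber is $f$-invariant, and defines a connected double cover of $S_h$ branched at $2s$ points. The map $f$ lifts to a pseudo-Anosov map of this cover with the same stretch factor. The cover has genus $2h-1+s$, so we can take $G'=2G+s_0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:single}]
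By Theorem~\ref{thm:main}, condition (ii) says that $\Lambda$ consists of bi-Perron units and that $g(\lambda)$ is bounded on $\Lambda$. By Lemma~\ref{lem:stabilize}, this is equivalent to (i).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:region}]
The second inclusion follows from the lower bound of Theorem~\ref{thm:main}. For the first, let $z$ be a nonreal interior point of $\Pi_k$. For large $R$, replace each nonleading coefficient of $(t-R)(t-Rz)(t-R\bar z)$ by a nearest integer congruent to $2$ modulo $4$. The resulting cubic is irreducible by Eisenstein's criterion. Its roots divided by $R$ tend to $1$, $z$ and $\bar z$ as $R\to\infty$.

Let $\lambda>1$ be such that $\lambda+1/\lambda$ is the real root. Then $\lambda$ is a bi-Perron unit with $\Sigma(\lambda)=\{\lambda^{\pm1},\sigma^{\pm1},\bar\sigma^{\pm1}\}$, where $\sigma/\lambda\to z$. For large $R$ we have $\kappa(\lambda)\le k$, and hence $g(\lambda)\le6^7Ck$. Finally, $\sigma$ is a conjugate of $\lambda$. Otherwise $\lambda$ would be cubic with norm $\lambda/|\sigma|^2$, which tends to $0$. So $z\in\cN_g$ whenever $g\ge6^7Ck$, and such points $z$ are dense in $\Pi_k$.
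\end{proof}

\section{Units with a large spectral gap}\label{sec:quadratic}

In this section we write down an explicit adapted matrix of size at most $5$ for the units in Theorem~\ref{thm:quadratic}. The first step, division by a linear polynomial to obtain coefficients of one sign, is familiar from proofs of Soittola's theorem \cite{BR}.

\begin{proof}[Proof of Theorem~\ref{thm:quadratic}]
A quadratic bi-Perron unit has norm $1$ and is realized on the torus. So assume that $\lambda$ has degree at least $3$. Then $\Sigma(\lambda)\smallsetminus\{\lambda\}$ has an element of modulus at least $1$, whence $\lambda\ge60d$.

Let $\theta=\lambda+2+1/\lambda$, and let $m\ge3$ be the odd one of the numbers $d-1$ and $d$. Multiply the minimal polynomial of $\theta$ by a power of the variable $y$ to get a monic polynomial $p(y)$ of degree $m+1$. Its other roots $\theta_1,\dots,\theta_m$ have modulus at most $\theta/(15d)$. Let $c=\lfloor\theta/2\rfloor$, so that $2\le\theta/c\le3$, and divide by $y-c$:
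\[
p(y)=(y-c)q(y)-e_{m+1},\qquad q(y)=y^m-e_1y^{m-1}-\dots-e_m .
\]

We claim that the integers $e_1,\dots,e_{m+1}$ are positive. By Horner's rule, $-e_j/c^j$ is the sum of the coefficients of $1,z,\dots,z^j$ in
\[
\Bigl(1-\frac\theta cz\Bigr)\prod_{i=1}^m\Bigl(1-\frac{\theta_i}cz\Bigr).
\]
The moduli of the nonconstant coefficients of the product over $i$ sum to at most $(1+\frac1{5d})^d-1<\frac14$. So $-e_j/c^j\le1-\frac\theta c+\frac14(1+\frac\theta c)<0$, as claimed. Also, both $c$ and $e_1=\theta+\sum\theta_i-c$ are at least $\theta/3>2m$.

By Lagrange's four-square theorem, $e_{m+1}=u_1^2+\dots+u_s^2$ with $1\le s\le4$ and positive integers $u_i$. Put $y=x+2+1/x$. Let $H$ be the symmetric matrix, with indices $0,\dots,s$, whose nonzero entries are
\[
H[0,0]=q(y),\qquad H[i,i]=y^m-cy^{m-1},\qquad H[0,i]=H[i,0]=-u_iy^{(m-1)/2}
\]
for $1\le i\le s$. For $|j|<m$, the ratio of the coefficients of $x^j$ in $y^m$ and in $y^{m-1}$ is $2m(2m-1)/(m^2-j^2)\le2m$. Since $c,e_1>2m$, the matrix $H$ has the form \eqref{eq:H} and satisfies (A1) and (A2).

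At $x=\lambda^{\pm1}$ we have $y=\theta$. As $q(\theta)=\sum u_i^2/(\theta-c)$, both $H(\lambda)$ and $H(1/\lambda)$ annihilate the positive vector
\[
w_0=1,\qquad w_i=\frac{u_i}{\theta^{(m-1)/2}(\theta-c)} .
\]
So (A3) holds with $w'=w$. The matrix $H$ has at most $13$ nonzero entries, and Theorem~\ref{thm:criterion} gives $g(\lambda)\le4m\cdot13(2m-1)+1\le104d^2$.

For the last statement we count, as in \cite{BRW}. Let $d=2n\ge4$. Consider the polynomials $t^n-a_1t^{n-1}-\dots-a_n$ with all $a_j\equiv2\pmod4$, with $R/2\le a_1\le R$, and with $|a_j|\le\eta R^j$ for $j\ge2$. They are irreducible. If $\eta=\eta(d)>0$ is small, each has a real root close to $a_1$ and its other roots are close to $0$, on the scale $R$. Write this real root as $\lambda+1/\lambda$ with $\lambda>1$.

For large $R$, we obtain at least a constant times $R^{n(n+1)/2}$ distinct units $\lambda\le2R$ that satisfy the hypothesis of the theorem. None of them occurs on the torus. By Eskin and Mirzakhani \cite{EM}, for $g\ge2$ there are $O(R^{6g-6})$ stretch factors of size at most $2R$ in genus at most $g$. So if all our units have $g(\lambda)\le g$, then $6g-6\ge n(n+1)/2>d^2/8$.
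\end{proof}

\section{Stretch factors in Penner's construction}\label{sec:penner}

In this section we prove Theorem~\ref{thm:penner}. We recall how stretch factors are computed in Penner's construction \cite{Penner88,ShinStrenner}. Put a weight on each curve of the collection. A twist about $c$ acts linearly on weights by adding $\sum_{c'}i(c,c')\,\mathrm{weight}(c')$ to the weight of $c$. A product of twists that involves every curve acts by a Perron--Frobenius matrix, whose leading eigenvalue is the stretch factor.

We first make the matrix of Proposition~\ref{prop:adapted} diagonally dominant. This is where the hypothesis on the unit circle is used. Let $l=C_0d^4$, $m=3l$ and $r=6d$.

\begin{lemma}\label{lem:dominant}
Let $\lambda$ be a bi-Perron unit of degree at most $d$ with no conjugate on the unit circle, and let $\mu$ be a sufficiently large power of $\lambda$. Then there are nonnegative integer $r\times r$ matrices $Q_j$, $|j|\le l$, with $Q_{-j}=Q_j^T$, such that $Q(x)=\sum Q_jx^j$ has the following properties.
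\begin{enumerate}[(i)]
\item $Q(\mu)w=(\mu^m-2+\mu^{-m})w$ for a positive vector $w$.
\item For each $\alpha$, the entry $Q_0[\alpha,\alpha]$ exceeds the sum of all the other entries $Q_j[\alpha,\beta]$ in row $\alpha$.
\item The supports of the $Q_j$ depend only on $d$. The matrix $\sum Q_j$ is irreducible, and $Q_1$ has a positive diagonal.
\end{enumerate}
\end{lemma}

\begin{proof}
A large power $\mu$ satisfies the hypothesis of Proposition~\ref{prop:adapted}(iii). Let $X_j$ and $\tau$ be given by that proposition for $\mu$. The entries in row $\alpha$ of all the $X_j$ sum to at most $L\tau$, where $L=2r^2(2d+3)$.

Let $|\Sigma(\mu)|=2n$, and write
\[
p(x)=\pm x^{-n}\prod_{\sigma\in\Sigma(\mu)}(x-\sigma)=\sum_{|j|\le n}p_jx^j,
\]
with the sign chosen so that $p_0\ge0$. Then $p_{-j}=p_j$. As the power tends to infinity, the roots outside the unit circle tend to infinity uniformly, and the remaining roots are their inverses. So the product of the $n$ large roots dominates the product over any other subset of the roots. It follows that $p_0>0$ and $\sum_{j\ne0}|p_j|/p_0\to0$. Also $p_0\le(4\mu)^d\le\tau$.

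Choose an integer $K$ with $(L+1)\tau\le Kp_0\le(L+2)\tau$. If the power is large enough, then $K\sum_{j\ne0}|p_j|<\tau/2$. Put
\[
Q(x)=\sum_jX_jx^j+(Kp(x)-2)I .
\]
Property (i) follows from (A3), since $p(\mu)=0$. By Proposition~\ref{prop:adapted}(ii), each $Q_j$ is nonnegative and has the same support as $X_j$, which gives (iii). Finally, $Q_0[\alpha,\alpha]\ge(L+\frac32)\tau-2$, while the other entries in row $\alpha$ sum to at most $(L+\frac12)\tau$. This gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:penner}]
Clearly (iii) implies (ii), and (ii) implies (i) by \cite{ShinStrenner}. Assume (i), and let $\mu$, $Q$ and $w$ be as in Lemma~\ref{lem:dominant}.

Let $\mathbf e_1,\dots,\mathbf e_r$ be the standard basis. Let $\mathcal V\subset\ZZ[x]^r$ consist of the vectors $\mathbf e_\alpha$, together with the vectors $\mathbf e_\alpha+x^j\mathbf e_\beta$ for which $Q_j[\alpha,\beta]>0$ and either $j>0$, or $j=0$ and $\alpha<\beta$. The set $\mathcal V$ depends only on $d$. We have
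\begin{equation}\label{eq:squares}
Q(x)=\sum_{v\in\mathcal V}n_v\,v(1/x)v(x)^T
\end{equation}
with positive integers $n_v$. Indeed, take $n_v=Q_j[\alpha,\beta]$ for $v=\mathbf e_\alpha+x^j\mathbf e_\beta$, and for $v=\mathbf e_\alpha$ let $n_v$ be the excess in Lemma~\ref{lem:dominant}(ii). Write $v_{\alpha,j}$ for the coefficient of $x^j\mathbf e_\alpha$ in $v$.

The collection $\mathcal C_d$ consists of two multicurves $\{a_{v,k}\}$ and $\{b_{\alpha,k}\}$, where $v\in\mathcal V$, $1\le\alpha\le r$ and $k\in\ZZ/m$, with
\[
i(a_{v,k},b_{\alpha,k+j})=v_{\alpha,j}\qquad(0\le j<m).
\]
To realize it, take one square for each intersection point and glue the squares as in Section~\ref{sec:squares}. The curves are the cores of the horizontal and vertical cylinders. The surface is connected by Lemma~\ref{lem:dominant}(iii). All intersections have the same sign, so the curves are in minimal position, and their complement is a union of disks. Since $l<m/2$, different curves have different intersection numbers with the collection, so no two are isotopic. All of this depends only on $d$.

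Let $f$ be the following product. For $k=0,1,\dots,m-1$ in turn, first twist $n_v$ times positively about each $a_{v,k}$, and then once negatively about each $b_{\alpha,k}$. For $k\in\ZZ$, define positive numbers
\[
B_{\alpha,k}=\mu^kw_\alpha,\qquad A_{v,k}=\mu^k\,\frac{n_v\,v(\mu)^Tw}{\mu^m-1}.
\]
They satisfy
\begin{align*}
A_{v,k}&=A_{v,k-m}+n_v\sum_{\alpha,j}v_{\alpha,j}B_{\alpha,k+j-m},\\
B_{\alpha,k}&=B_{\alpha,k-m}+\sum_{v,j}v_{\alpha,j}A_{v,k-j}.
\end{align*}
The first identity is the definition of $A_{v,k}$. By \eqref{eq:squares}, the second says that $(1-\mu^{-m})w=Q(\mu)w/(\mu^m-1)$, which is Lemma~\ref{lem:dominant}(i).

Give $a_{v,k}$ and $b_{\alpha,k}$ the initial weights $A_{v,k-m}$ and $B_{\alpha,k-m}$, for $0\le k<m$. By induction on $k$, the two identities show that step $k$ changes these weights to $A_{v,k}$ and $B_{\alpha,k}$. So $f$ multiplies a positive weight vector by $\mu^m$. Its stretch factor is therefore $\mu^m$, which is a power of $\lambda$.
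\end{proof}

\end{document}
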